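\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newtheorem{them}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title{Gibbs states of the planar disordered ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Aizenman and Higuchi proved that every Gibbs state of the homogeneous Ising ferromagnet on $\Z^2$ is a mixture of the plus and minus states. We prove the same for the ferromagnet with bounded i.i.d.\ couplings, at every non-critical temperature. The law of the couplings is otherwise arbitrary, so the result covers strong disorder and the Ising model on a supercritical percolation cluster. Almost surely, then, no boundary condition pins an infinite interface, even one chosen with full knowledge of the couplings. This is the positive-temperature counterpart of the absence of bigeodesics in first-passage percolation. We also show that the quenched surface tension is a continuously differentiable norm throughout the low-temperature phase.
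\end{abstract}

\section{Introduction}

Attach a random coupling $J_e\ge0$ to each nearest-neighbor edge $e$ of $\Z^2$, and fix an inverse temperature $\beta\in(0,\infty)$. For a finite set $\Lambda\subset\Z^2$ and $\tau\in\{\pm1\}^{\Z^2}$, let $\mu^\tau_\Lambda$ be the probability measure on configurations equal to $\tau$ off $\Lambda$ given by
\[
\mu_\Lambda^\tau(\sigma)\ \propto\ \exp\Big(\beta\sum_{\{x,y\}\cap\Lambda\ne\emptyset}J_{xy}\sigma_x\sigma_y\Big).
\]
A \emph{Gibbs state} is a probability measure on $\{\pm1\}^{\Z^2}$ having these kernels as conditional distributions. The constant boundary conditions produce a largest Gibbs state $\mu^+$ and a smallest one $\mu^-$.

For constant couplings, $\mu^+$ and $\mu^-$ are the only extremal states \cite{Aiz,Hig}. A row of weak bonds can trap an interface and create further states, and a random environment contains arbitrarily long stretches of weak bonds. Still, disorder is expected to roughen a planar interface, not to trap it \cite{HH}. This leads to the following conjecture, whose ground state version is discussed in \cite[Chapter~1]{N97}.

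\begin{conjecture}\label{conj}
For i.i.d.\ ferromagnetic couplings on $\Z^2$, almost surely every Gibbs state is a convex combination of $\mu^+$ and $\mu^-$.
\end{conjecture}

We prove this for bounded couplings, away from the critical point
\[
\beta_c=\inf\{\beta:\E\,\mu^+(\sigma_0)>0\}.
\]

\begin{thm}\label{thm:intro}
Let $(J_e)$ be i.i.d., nonnegative and bounded, and let $\beta\neq\beta_c$. Almost surely, the set of Gibbs states is $\{t\mu^++(1-t)\mu^-:0\le t\le1\}$.
\end{thm}

The theorem concerns all Gibbs states at once. They need not depend on the couplings in a translation-covariant way, and their interfaces need not have a prescribed direction. No unproved hypothesis on the surface tension is made.

\section{Main results}

\subsection{Assumptions}

For $\beta<\beta_c$ the Gibbs state is unique, and constant couplings are covered by \cite{Aiz,Hig}. After rescaling, we may therefore assume from now on:
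\begin{enumerate}
\item[{\bf A}] The $J_e$ are i.i.d., take values in $[0,1]$ and are not almost surely constant, and $\beta_c<\beta<\infty$.
\end{enumerate}
We write $\P,\E$ for the law of the couplings, $|\cdot|$ for the Euclidean norm and $\Lambda_n=[-n,n]^2$. Constants $c,C>0$ are deterministic and may change from line to line.

Add the diagonals $\{x,x+(1,1)\}$ to $\Z^2$, with coupling zero. This gives a triangulation $\TT$ and leaves the model unchanged. Clusters of spins always refer to $\TT$. A \emph{point} is the midpoint of an edge of $\TT$. The \emph{star} of a triangle consists of the three segments from its centroid to the points on its sides, and $\DD$ is the union of all stars. Thus $\DD$ is a subdivided hexagonal lattice. Given $\sigma$, let $\eta(\sigma)\subset\DD$ consist of both edges at each point lying between opposite spins. Its components are simple loops and doubly infinite simple paths, which we call \emph{contours}.

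\subsection{Main results for the ferromagnet}

\begin{them}\label{thm:gibbs}
Assume {\bf A}. The following hold for almost every $(J_e)$.
\begin{enumerate}
\item Under every Gibbs state, all contours are almost surely finite.
\item The only extremal Gibbs states are $\mu^+$ and $\mu^-$.
\end{enumerate}
\end{them}

Let $T(a,b)$ be minus the logarithm of the two-point function of the Kramers--Wannier dual model, defined in Section~\ref{sec:weights}. It is the free energy of an interface from $a$ to $b$. The \emph{surface tension} is $g(x)=\lim_n\E T(0,nx)/n$, where locations are rounded to nearest points.

\begin{them}\label{thm:tension}
Assume {\bf A}. Then $g$ is a norm, and for $g(a)=g(v)=1$ and $0<\theta\le1/2$,
\[
g(a+\theta v)+g(a-\theta v)-2\le C\theta\,(\log1/\theta)^{-c}.
\]
In particular $g$ is $C^1$ away from the origin, so the Wulff shape has no facets.
\end{them}

\begin{remark}
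At $\beta_c$ the Gibbs state is unique provided the magnetization vanishes there. We do not prove that it vanishes, and we do not treat unbounded couplings. These are the cases of Conjecture~\ref{conj} that this paper does not cover.
\end{remark}

\subsection{Connection to bigeodesics}

At zero temperature $T/2\beta$ becomes the first-passage metric on the dual lattice. For continuous couplings, nonconstant ground states exist exactly when this metric has a bigeodesic \cite{N97}. Theorem~\ref{thm:gibbs} is thus the analogue of the absence of bigeodesics, but it is not a consequence of it. For example, if $J_e\in\{1/2,1\}$ and the smaller value has probability close to one, then doubly infinite oriented paths of weak bonds are bigeodesics, while Theorem~\ref{thm:gibbs} still applies.

\subsection{A uniform midpoint theorem}

The midpoint problem asks whether a long geodesic avoids a given vertex with high probability. For Ising interfaces we obtain this uniformly in the boundary condition.

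\begin{cor}
Assume {\bf A}. Almost surely, for every $k$,
\[
\lim_{n\to\infty}\ \sup_\tau\ \mu^\tau_{\Lambda_n}(\text{a contour joins }\Lambda_k\text{ to }\Lambda_n^c)=0 .
\]
\end{cor}
\begin{proof}
Otherwise some subsequential limit is a Gibbs state in which the probability of a contour from $\Lambda_k$ to $\Lambda_r^c$ is bounded below in $r$. This contradicts Theorem~\ref{thm:gibbs}.
\end{proof}

\section{Background and sketch of proofs}

\subsection{Previous results on Gibbs states and ground states}

The Aizenman--Higuchi theorem was simplified by Georgii and Higuchi \cite{GH} and made quantitative by Coquille and Velenik \cite{CV}. It has been extended to Potts and random-cluster models \cite{CDIV,GM}. These proofs compare a state with its translates and reflections, or use Gaussian fluctuations of interfaces. Neither tool is available for a fixed realization of random couplings. The surface tension of the dilute model was studied by Wouts \cite{Wouts}.

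At zero temperature, Licea and Newman \cite{LN} excluded bigeodesics for almost every fixed pair of directions, and Wehr and Woo \cite{WW} excluded them in a half-plane. Damron and Hanson \cite{DH} treated every fixed direction, assuming differentiability of the limit shape, by ordering half-plane geodesics and their Busemann functions. That scheme is the starting point of this paper. Ahlberg and Hoffman \cite{AH} developed a theory that does not assume differentiability. A recent preprint of OpenAI \cite{O1} excludes all planar bigeodesics for continuous weights under a moment condition; we do not use that result. A second preprint \cite{O2} proves differentiability of the limit shape for Gamma weights, and its method has been adapted to last-passage percolation in \cite{JRS}.

\subsection{Results in related models}

The directed analogue of an Ising interface is the directed polymer. Janjigian and Rassoul-Agha \cite{JR} excluded translation-covariant bi-infinite polymer measures for general weights. Busani and Sepp\"al\"ainen \cite{BS} excluded all nontrivial ones in the solvable inverse-gamma model. In four or more dimensions, weakly disordered ferromagnets do have nonconstant ground states \cite{BGP}.

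\subsection{Sketch of proofs}

In Section~\ref{sec:tension} we show that dual correlations decay exponentially for all $\beta>\beta_c$, and that $T$ equals $g$ up to an error with a power saving. In Section~\ref{sec:smooth} we prove Theorem~\ref{thm:tension}. Its logarithmic modulus is summable along scales $r,r^{1+c},r^{(1+c)^2},\dots$, and as a result $\nabla g$ converges along each end of every infinite contour. In particular, an infinite contour crosses some rational line only finitely often.

Cut the plane along that line. For a Gibbs state in one half-plane, let $F(j)$ be the relative partition function of an interface starting at position $j$ on the line. Then $-\log F$ plays the role of a Busemann function. In Section~\ref{sec:order} we show that the extremal half-plane states are totally ordered, and that $F'/F$ is monotone and \emph{unbounded} for any two of them.

A state with an infinite contour yields extremal states on the two sides with $F^1(j)F^2(j)\to0$ as $|j|\to\infty$. By stationarity, a positive density of positions would then be maximizers of such products. Independence of the two half-planes arranges all these pairs along a single monotone curve. Measured in a window of $n$ positions, the curve has length $O(n)$. But unboundedness of the ratios forces the distance between pairs with different maximizers to diverge. Hence there are only $o(n)$ maximizers, a contradiction. This count is carried out in Section~\ref{sec:pairs}.

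We use the Griffiths and FKG inequalities, extremal decomposition \cite{Geo} and the basic theory of the random-cluster model \cite{Gri} without further comment.

\section{Contours and surface tension}\label{sec:tension}

\subsection{Contour weights}\label{sec:weights}

Of the two edges of $\DD$ at the midpoint of $e$, give one the weight $w_e=e^{-2\beta J_e}$ and the other the weight $1$, by a translation-invariant rule. For an edge set $\eta$, let $w^\eta$ be the product of its weights and $\partial\eta$ its set of vertices of odd degree. For a finite subgraph $D\subset\DD$, put
\[
Z_D(A)=\sum_{\eta\subset D,\ \partial\eta=A}w^\eta,\qquad Z_D=Z_D(\emptyset),\qquad \la A\ra_D=Z_D(A)/Z_D ,
\]
and let $P_D^A$ be the law proportional to $w^\eta$ on $\{\partial\eta=A\}$. Two such edge sets differ by the boundary of a finite set of sites. So if $D$ is a union of stars, then in any Gibbs state the law of $\eta\cap D$ given $\eta\setminus D$ is $P^A_D$, for a set $A$ of points.

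The numbers $\la A\ra_D$ are the correlations of a ferromagnet on $D$, written in high-temperature expansion. By Griffiths' inequalities they lie in $[0,1]$, increase with $D$ and with the weights, and satisfy
\begin{equation}\label{eq:gks}
\la A\triangle A'\ra_D\ge\la A\ra_D\la A'\ra_D .
\end{equation}
If $D^+$ is obtained by adding an edge $\{b,b'\}$ of weight $t$, then
\begin{equation}\label{eq:add}
Z_{D^+}(A)=Z_D(A)+tZ_D(A\triangle\{b,b'\}).
\end{equation}
Write $G_D(a,b)=\la\{a\}\triangle\{b\}\ra_D$ and $T_D=-\log G_D$. For infinite $D$ take increasing limits, and drop the subscript when $D=\DD$. For a region $B\subset\R^2$, the subscript $B$ refers to the graph formed by the edges at points of $B$. By \eqref{eq:gks}, $T$ is a pseudometric with $T(a,b)\le C|a-b|$, so $g$ exists and is a seminorm.

For a simple path $\gamma\subset D$ between two points, let $q_D(\gamma)=w^\gamma Z_{D\setminus\gamma}/Z_D$, where $D\setminus\gamma$ omits all edges touching $\gamma$. The next lemma contains the standard properties of this random-line representation; see \cite{PV}.

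\begin{lem}\label{lem:lines}
Let $D$ be finite, and let $a,b$ and $a_0,\dots,a_k$ be points.
\begin{enumerate}
\item[(a)] $G_D(a,b)=\sum_{\gamma:a\to b}q_D(\gamma)$, and $q_D(\gamma)$ is nonincreasing in $D$.
\item[(b)] The paths $\gamma_1\cdots\gamma_k$ in which $\gamma_i$ runs from $a_{i-1}$ to $a_i$ inside a subgraph $D_i$ have total $q_D$-weight at most $\prod_iG_{D\cap D_i}(a_{i-1},a_i)$.
\item[(c)] If $A$ is a set of points and $\gamma$ runs from $a$ to $b$, then
\[
P^A_D(\gamma\subset\eta)\le q_D(\gamma)\frac{\la A\triangle\{a,b\}\ra_D}{\la A\ra_D}\le\frac{q_D(\gamma)}{G_D(a,b)} .
\]
\end{enumerate}
\end{lem}
\begin{proof}
Points have degree at most two and centroids at most three. So an edge set with boundary $\{a,b\}$ is uniquely a path together with loops disjoint from it, which gives the formula in (a). By \eqref{eq:add}, $Z_D/Z_{D\setminus\gamma}$ is a product of factors $1+tG$, one for each edge touching $\gamma$, and each factor increases with $D$.

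For (b), we have $q_D(\gamma_1\gamma_2)=q_D(\gamma_1)q_{D'}(\gamma_2)$, where $D'$ omits the edges touching $\gamma_1\setminus\{a_1\}$. By (a), the sum over $\gamma_2\subset D_2$ is at most $G_{D'\cap D_2}\le G_{D\cap D_2}$. Now use induction, summing over the last piece first.

For (c), if $\gamma\subset\eta$ then $\eta\setminus\gamma$ has boundary $A\triangle\{a,b\}$ and lies in the graph $D'$ that omits the edges touching interior vertices of $\gamma$. Since $Z_{D'}=Z_{D\setminus\gamma}$, the first bound follows from monotonicity in $D$. The second is \eqref{eq:gks}.
\end{proof}

Let $\phi_D$ be the free random-cluster measure on $D$ with cluster weight $2$ and edge parameters $2w/(1+w)$, so that $G_D(a,b)=\phi_D(a\leftrightarrow b)$. Let $N_{ab}$ be the least number of closed edges that must be opened to connect $a$ to $b$. Part (c) below is due to Grimmett and Piza \cite{GP}.

\begin{lem}\label{lem:infl}
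Let $V=-\log\sum G_D(a,b)<\infty$, where the sum is over a set of pairs of points. For edges $e$ of $\Z^2$, put $d_e=(2\beta)^{-1}\partial V/\partial J_e$.
\begin{enumerate}
\item[(a)] $0\le d_e\le1$, and varying $J_e$ changes $d_e$ by at most a constant factor.
\item[(b)] For a single pair, $\sum_ed_e\le\sum_\gamma|\gamma|\,q_D(\gamma)/G_D(a,b)$.
\item[(c)] For a single pair, $\sum_e(1-w_e)d_e\ge\phi_D(N_{ab})$.
\item[(d)] $\sum_ed_e\ge c(V-1)/\log(|D|+1)$, where $|D|$ is the number of edges.
\end{enumerate}
\end{lem}
\begin{proof}
As a function of $w_e\in[e^{-2\beta},1]$, $e^{-V}$ is an increasing ratio of two affine functions with nonnegative coefficients. Differentiation gives (a).

For a single pair, $d_e$ is the probability that $\eta$ contains the edge of weight $w_e$ under $P_D^{\{a,b\}}$, minus the same probability under $P_D^\emptyset$. The latter increases with $D$, by \eqref{eq:add}. Given the path $\gamma$, the loops have law $P^\emptyset_{D\setminus\gamma}$. So $d_e$ is at most the probability that $\gamma$ uses the edge, proving (b).

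For (c), let $O$ be the number of open edges. Differentiating $\phi_D$ shows that the left side equals $\mathrm{Cov}(O,1_{a\leftrightarrow b})/\phi_D(a\leftrightarrow b)$. The variable $O+N_{ab}$ is increasing, and $N_{ab}$ vanishes on $\{a\leftrightarrow b\}$. So (c) follows from FKG.

For (d), we have $N_{ab}\le k:=2\phi_D(N_{ab})$ with probability at least $1/2$. Opening at most $k$ edges shows that $G_D(a,b)\ge\frac12(c/(|D|+1))^k$. With (c), this proves (d) for one pair. For several pairs, $d_e$ is a weighted average, and each $T_D(a,b)$ is at least $V$.
\end{proof}

\subsection{Exponential decay}

\begin{prop}\label{prop:decay}
For all points $a,b$, we have $\E G(a,b)\le Ce^{-c|a-b|}$. In particular, $g$ is a norm.
\end{prop}
\begin{proof}
Fix $\beta_c<\beta_1<\beta_2<\beta$.

\emph{Many circuits.} Average the wired random-cluster measure on $\Z^2$ at $\beta_1$ over the couplings. The result has the symmetries of $\Z^2$, and it is positively associated by the FKG and Harris inequalities. It percolates almost surely, by tail triviality for fixed couplings and ergodicity of $\P$. By the square-root trick, a $2n\times6n$ rectangle is crossed the short way with probability tending to one.

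K\"ohler-Schindler and Tassion \cite[Theorem~1]{KT} proved that for each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. For every symmetric, positively associated bond percolation on $\Z^2$, the probability of crossing a $2\rho n\times2n$ rectangle the long way is at least $\psi_\rho$ of the probability of crossing it the short way. It follows that large annuli of any fixed aspect ratio, however thin, contain open circuits with probability tending to one. So the expected number of disjoint open circuits separating $a$ from $b$, divided by $\log|a-b|$, tends to infinity.

Let $D$ be a large box. After the edges of weight one are contracted, $\phi_D$ is dual to a wired measure on $\Z^2$, and each of these circuits contributes to $N_{ab}$. Since $1-w_e\le2\beta J_e$, Lemma~\ref{lem:infl}(c) gives $\beta\,\partial_\beta T_D\ge\phi_D(N_{ab})$ at every inverse temperature. Integrate from $\beta_1$ to $\beta_2$. For every $A$, all large $|a-b|$ and all large $D$, we get
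\begin{equation}\label{eq:superlog}
\E T_D(a,b)\ge A\log|a-b|\qquad\text{at }\beta_2 .
\end{equation}

\emph{From the mean to a moment.} Let the inverse temperature $\beta'$ run over $[\beta_2,\beta]$. Put $s=\kappa(\beta'-\beta_2)\le1$ and $u(\beta')=s^{-1}\log\E e^{-sT_D}$. Then
\[
u'\,\E e^{-sT_D}=\kappa s^{-2}\,\mathrm{Ent}(e^{-sT_D})-2\sum_e\E[J_ed_ee^{-sT_D}] .
\]
By Lemma~\ref{lem:infl}(a), the oscillation of $T_D$ in $J_e$ is at most $Cd_e\le C$. Tensorization of entropy and the bound $\mathrm{Ent}(e^Y)\le(\mathrm{osc}\,Y)^2\,\E e^Y$ give
\[
\mathrm{Ent}(e^{-sT_D})\le Cs^2\sum_e\E[d_ee^{-sT_D}]\le Cs^2\sum_e\E[J_ed_ee^{-sT_D}].
\]
The last step holds because $\E J_e>0$ and varying $J_e$ changes $d_ee^{-sT_D}$ by a bounded factor. So $u$ is nonincreasing if $\kappa$ is small. Its limit at $\beta_2$ is $-\E T_D$, and $G_D\le e^{-sT_D}$. By \eqref{eq:superlog}, $\E G(a,b)$ decays faster than every power at $\beta$.

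\emph{Iteration.} Fix a large $m$. Given a path from $a_0=a$ to $b$, and as long as $|a_i-b|>3m$, let $b_i$ be the first point after $a_i$ at distance at least $m$ from $a_i$. Let $a_{i+1}$ be the point following the last visit to the ball of radius $3m$ about $a_i$. The balls $B_i$ of radius $m+1$ about the $a_i$ are disjoint, and there are at most $Cm^2$ choices for $(b_i,a_{i+1})$. Apply Lemma~\ref{lem:lines}(b), keeping only the independent factors $G_{B_i}(a_i,b_i)$. This gives
\[
\E G(a,b)\le\sum_{k\ge|a-b|/(3m+1)-1}(Cm^2m^{-3})^k ,
\]
which is the claimed bound. Positivity of $g$ follows from Jensen's inequality.
\end{proof}

\begin{cor}\label{cor:plus}
Almost surely, $\mu^+$ has no infinite minus cluster.
\end{cor}
\begin{proof}
In a box with plus boundary condition, a minus cluster of diameter at least $r$ containing $x$ is surrounded by a loop. That loop has points $a,b$ with $|a-b|\ge\max(r,|a-x|)$. By Lemma~\ref{lem:lines}(c) with $A=\emptyset$, this event has probability at most $\sum G(a,b)$, summed over such pairs. The sum does not depend on the box, and almost surely tends to zero as $r\to\infty$.
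\end{proof}

\subsection{Approximation by the norm}

For each rational direction fix a \emph{wall}: a path $L=(\ell_j)_{j\in\Z}$ that is geodesic for the graph distance of $\TT$ and satisfies $\ell_{j+m_L}=\ell_j+v_L$, with $v_L$ in that direction. If $H$ is the set of sites on one side of $L$, let $\DD_H$ be the union of the stars on that side, and write $G_H,T_H$ for $G_{\DD_H},T_{\DD_H}$. Constants may depend on the wall. An event holds \emph{with overwhelming probability} if its complement has probability $O(n^{-A})$ for every $A$. Put $\alpha=1/25$.

\begin{prop}\label{prop:approx}
With overwhelming probability, $|T(a,b)-g(b-a)|\le n^{1-\alpha}$ for all points $a,b\in\Lambda_n$. The same holds for $T_H$ and points of $\DD_H\cap\Lambda_n$.
\end{prop}
\begin{proof}
The \emph{$m$-skeleton} of a path is obtained by stopping it each time it has moved a distance $m$ since the last stop, and at its end. From a given start to a given end there are at most $(Cm)^k$ skeletons with $k$ steps.

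\emph{Concentration.} Let $B=\Lambda_{n^2}$ and $m=n^{1/10}$. With overwhelming probability, $G(x,y)\le e^{-c|x-y|}$ for all $x,y\in\Lambda_{n^2+1}$ with $|x-y|\ge m$. We have $G_B(a,b)\ge e^{-Cn}$, so on this event Lemma~\ref{lem:lines} shows that paths leaving $B$ are negligible:
\begin{equation}\label{eq:local}
T(a,b)\le T_B(a,b)\le T(a,b)+1 .
\end{equation}
On the same event, paths in $B$ of length at least $Cm^2(k+1)$ have total weight at most $(Cme^{-cm})^k\le e^{-k}$. By Lemma~\ref{lem:infl}(b), $\sum_ed_e\le Cm^2n$ for $V=T_B(a,b)$. In any case $\sum_ed_e\le Cn^4$.

For a function $V$ of independent variables and $k\ge2$, one has $\|V-\E V\|_k\le C_k\|(\sum_e(\mathrm{osc}_eV)^2)^{1/2}\|_k$, where $\mathrm{osc}_e$ is the oscillation in one variable \cite[Theorem~2]{BBLM}. Here the right side is at most $C_kn^{3/5}$. Hence, with overwhelming probability,
\begin{equation}\label{eq:conc}
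|T(a,b)-\E T(a,b)|\le n^{2/3}\qquad\text{for all }a,b\in\Lambda_n .
\end{equation}

\emph{The mean.} We follow Alexander's convex hull method \cite{Ale}. Let $h(x)=\E T(0,x)+C$, with $C$ so large that $h$ is subadditive on $\R^2$. Then $h\ge g$. Fix a unit vector $u$, and now let $m=n^{1/2}$. Choose couplings for which \eqref{eq:local} and \eqref{eq:conc} hold at scale $n^2$, and \eqref{eq:conc} holds at scale $2m$ around every site of $\Lambda_{n^4}$. By Lemma~\ref{lem:lines}(b), some $m$-skeleton $x_0,\dots,x_k$ from $0$ to $n^2u$ in $\Lambda_{n^4}$ has
\[
\sum_iT(x_{i-1},x_i)\le T(0,n^2u)+1+k\log(Cm).
\]
Its increments $y_i$ therefore satisfy $\sum_ih(y_i)\le h(n^2u)+Cn^{4/3}+Ckm^{2/3}$. Since $h(y_i)\ge cm$ for $i<k$, we get $k\le Cn^2/m$, and so
\[
\sum_ih(y_i)\le h(n^2u)+Cn^{2-1/6}.
\]
By Carath\'eodory's theorem, $n^{-1}\sum_i(y_i,h(y_i))\in\R^3$ is a nonnegative combination of three of the vectors $(y_i,h(y_i))$. Rounding the coefficients down and using subadditivity gives $h(nu)\le n^{-1}\sum_ih(y_i)+Cm$. Thus
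\[
h(nu)/n\le h(n^2u)/n^2+Cn^{-1/6}.
\]
Iteration yields $h(nu)\le g(nu)+Cn^{5/6}$. With \eqref{eq:conc}, this proves the first claim with error $n^{6/7}$.

\emph{Half-planes.} We have $T_H\ge T$. For the upper bound, move $a$ and $b$ a distance $Cn^{2/3}$ into $H$, and divide the segment between them into pieces of length about $n^{1/3}$. Apply \eqref{eq:local} and the bound just proved to each piece. The total error is $O(n^{2/3}+n^{1-1/21})$.
\end{proof}

\section{Smoothness and directions}\label{sec:smooth}

\subsection{Excluding approximate corners}

Steps 1 and 2 of the next proof, parallel trials and a change of measure in a tube, have counterparts in the differentiability proof of \cite{O2}; see also \cite{JRS}. The induction in Step 3 is what gives a rate.

\begin{prop}\label{prop:corner}
There are $\delta>0$ and $A\ge2$ such that, for all large $\lambda$, no pair of linearly independent linear forms $X,Y$ on $\R^2$ satisfies both
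\begin{equation}\label{eq:corner}
g\ge|X|+|Y|\ \text{ on }\R^2,\qquad g\le(1+\lambda^{-A})X+(1+\delta)|Y|\ \text{ on }\{X\ge\lambda|Y|\}.
\end{equation}
\end{prop}
\begin{proof}
Fix an integer $M\ge2$ with $(6M)^{1-\alpha}\le M^{1-\alpha/2}$, and set
\[
K=6M,\qquad\epsilon=\frac1{2K^2(2M+1)^2},\qquad\epsilon'=\frac\epsilon{2K},\qquad\delta=\frac{\epsilon'}{1024M}.
\]
Let $h_0=\lambda^{2/\alpha}$, $h_i=M^ih_0$ and $n_i=K^ih_0^5$. Let $I$ be the least integer with $M^{I\alpha/2}\ge h_0^5$, and choose $A\ge2$ so that $n_I\le\lambda^A$ for large $\lambda$. Below, $(n,h)=(n_i,h_i)$ for some $i\le I$. Asymptotic notation refers to $\lambda\to\infty$ and is uniform in $X,Y,i$.

Suppose \eqref{eq:corner} holds. Then $|x|\le C(|X(x)|+\lambda|Y(x)|)$. Also, $X$ and $Y$ change by at most a constant $c_0$ between consecutive points of a path. An \emph{$(n,h)$-box} is a translate $R$ of $\{0\le X<n,\ |Y|\le h\}$. Its left and right \emph{ends} are the corresponding translates of the parts where $X<c_0$ and $X\ge n-c_0$. Put
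\[
V(R)=-\log\sum_{a,b}G_R(a,b),
\]
where $a$ runs over the points in the left end and $b$ over those in the right end. Our boxes contain $\lambda^{O(1)}=e^{o(h)}$ points. Let $\mathcal P_i$ be the statement that $\P(V(R)<n_i+h_i)\le\epsilon$ for every $(n_i,h_i)$-box.

\emph{Step 1: large gains are rare.} Call an $(n,Mh)$-box $R$ \emph{sound} if
\[
T_R(x,y)\ge X(y-x)+|Y(y-x)|-h/8
\]
whenever $x,y\in R$ and either $x$ is in the left end or $y$ is in the right end. We claim that $R$ is sound with probability at least $1-\epsilon'$. The hypothesis \eqref{eq:corner} is invariant under changing the sign of $X$ or of $Y$. So if the claim fails, we may assume that with probability at least $\epsilon'/4$ there are $x$ in the left end and $y\in R$ with $T_R(x,y)<(X+Y)(y-x)-h/8$. Call this a success.

Start from a point $y_0$. Given $y_{l-1}$, let $R_l$ be a lattice translate of $R$ whose left end is centered at displacement $(X,Y)=(10\lambda Mh,4Mh)+O(1)$ from $y_{l-1}$. If $R_l$ is a success, let $x_l,y_l$ be a pair as above. Otherwise let $x_l=y_l$ be a point of its left end. Each box lies at larger values of $Y$ than all earlier ones. Hence each trial succeeds with conditional probability at least $\epsilon'/4$. By \eqref{eq:corner},
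\[
g(x_l-y_{l-1})\le(X+Y)(x_l-y_{l-1})+7\delta Mh .
\]
Run $k$ trials, where $k$ is a large fixed power of $\lambda$. With probability tending to one, at least $\epsilon'k/8$ succeed. By Proposition~\ref{prop:approx} and a union bound, we may also assume that on every jump $T$ exceeds $g$ by at most $(C\lambda Mh)^{1-\alpha}=o(h)$. The triangle inequality then gives
\[
T(y_0,y_k)\le(X+Y)(y_k-y_0)+8\delta Mhk-\epsilon'hk/64\le g(y_k-y_0)-\epsilon'hk/128 .
\]
Since $|y_k-y_0|\le Ck\lambda^A$, this contradicts Proposition~\ref{prop:approx} if the power is large enough.

\emph{Step 2: $\mathcal P_0$ holds.} Here $n=h^5$, and an $(n,h)$-box involves $N\le C\lambda nh\le Ch^7$ couplings. By Step 1, $\P(V<n-h)\le\epsilon'$. We show that $\P(|V-n|\le h)\to0$.

Under $\P_s$, independently with probability $s$, replace each of these couplings by its maximum with an independent copy. The new marginal has density in $[1-s,1+s]$ with respect to the old one. So $\P_s$ is within $Cs\sqrt N$ of $\P$ in total variation.

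Let $\hat V$ be $V$ truncated to $[n-2h,n+2h]$. The derivative of $\E_s\hat V$ is a sum over $e$ of the expected increase caused by replacing the law of $J_e$ by the law of the maximum. Given the other couplings, this increase is nonnegative. On $\{|V-n|\le h\}$ it is at least $cd_e$, by Lemma~\ref{lem:infl}(a) and because $J_e$ is not constant. Using Lemma~\ref{lem:infl}(d) and integrating from $0$ to $s$,
\[
4h\ge\frac{csn}{\log h}\Big(\P(|V-n|\le h)-Cs\sqrt N\Big).
\]
Take $s=h^{-15/4}$.

\emph{Step 3: $\mathcal P_i$ implies $\mathcal P_{i+1}$.} Cut a $(Kn,Mh)$-box into $K$ consecutive $(n,Mh)$-boxes, called blocks. Cover each block by $2M+1$ thin $(n,h)$-boxes with centers spaced by $h$ in $Y$. A block is \emph{good} if it is sound and all its thin boxes have $V\ge n+h$.

A sound block has $V\ge n-h/7$. A path from $a$ to $b$ across a good block $R$ either stays in one thin box or visits a point $z$ with $|Y(z-a)|\ge h/2$. In the second case $T_R(a,z)+T_R(z,b)\ge n+h/4-2c_0$. By Lemma~\ref{lem:lines}(b), a good block has $V\ge n+h/5$.

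Outside an event of probability at most $K\epsilon'+K^2(2M+1)^2\epsilon^2=\epsilon$, all blocks are sound and at most one is not good. A crossing of the long box contains successive crossings of all the blocks. By Lemma~\ref{lem:lines}(b) again, the long box then has
\[
V\ge Kn+(K-1)h/5-h/7-o(h)\ge Kn+Mh .
\]

\emph{Step 4: $\mathcal P_I$ fails.} For $i=I$, our choices give $n^{1-\alpha}\le h/h_0=o(h)$. Let $R=\{0\le X<n,\ |Y|\le h\}$. Take points $a,b$ with $Y(a),Y(b)=O(1)$, $X(a)\in[-C,0)$ and $X(b)\in[n,n+C]$. By \eqref{eq:corner} and Proposition~\ref{prop:approx}, $T(a,b)\le n+o(h)$ with probability tending to one.

A path from $a$ to $b$ either contains a crossing of $R$ or has a first point $z$ outside $\{|X|\le2n,\ |Y|\le h\}$. For such $z$ we have $g(z-a)+g(b-z)\ge n+2h-O(1)$. Therefore, with probability tending to one,
\[
e^{-n-o(h)}\le G(a,b)\le e^{-V(R)}+e^{-n-h}.
\]
So $V(R)\le n+o(h)$, which contradicts $\mathcal P_I$.
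\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tension}]
Let $\omega(\theta)$ be the maximum of $[g(a+\theta v)+g(a-\theta v)-2]/\theta$ over $g(a)=g(v)=1$. It is nondecreasing and at most $2$. Put $\theta'=\theta^{2A+2}$. By iteration, it suffices to show that for small $\theta$,
\[
\omega(\theta')\le\max\{\theta,\ \omega(\theta)/(1+\delta/6)\}.
\]
Suppose not, and let $a,v$ attain $\omega(\theta')$. Let $p_\pm$ be subgradients of $g$ at $a\pm\theta'v$, and define $X=(p_++p_-)/2$ and $Y=(p_+-p_-)/2$. Then $g\ge|X|+|Y|$, and
\[
X(a)\ge1-2\theta',\qquad|Y(a)|\le\theta',\qquad Y(v)\ge\omega(\theta')/2\ge\theta/2 .
\]
The vectors $z_\pm=a\pm\theta v$ satisfy $\pm Y(z_\pm)\ge\theta\omega(\theta')/3\ge\theta^2/3$. The values of $g-X-|Y|$ at these two vectors are nonnegative, and their sum is at most
\[
\theta(\omega(\theta)-\omega(\theta'))+4\theta'\le\delta\theta\omega(\theta')/3 .
\]
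Hence $g\le X+(1+\delta)|Y|$ at $z_\pm$. At $z_0=a-vY(a)/Y(v)$ we have $Y=0$ and $g\le(1+C\theta'/\theta)X$. Take $\lambda=6/\theta^2$. The two cones spanned by $z_0$ and $z_\pm$ cover $\{X\ge\lambda|Y|\}$, so convexity gives \eqref{eq:corner}. This contradicts Proposition~\ref{prop:corner}.
\end{proof}

We will use Theorem~\ref{thm:tension} in the following form. If $p\le g$ is linear, $b\neq0$ and $\theta\le1/4$, then
\begin{equation}\label{eq:cap}
p\cdot b\ge(1-\theta)g(b)\quad\Longrightarrow\quad|p-\nabla g(b)|\le C(\log1/\theta)^{-c}.
\end{equation}
To see this, normalize $g(b)=g(v)=1$, and bound $g(b+\sqrt\theta v)$ and $g(b-\sqrt\theta v)$ from below using $p$ and $\nabla g(b)$ respectively.

\subsection{Directions of contours}

Call $\eta$ \emph{$r$-straight} if, for every integer $s\ge r$ and all points $x,y,z\in\Lambda_s$ lying in this order on a subpath of $\eta$,
\begin{equation}\label{eq:straight}
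g(y-x)+g(z-y)\le g(z-x)+4s^{1-\alpha}.
\end{equation}
By Lemma~\ref{lem:lines}(b) and (c), in any Gibbs state three given points lie in order on a subpath with probability at most $G(x,y)G(y,z)/G(x,z)$. By Borel--Cantelli, the bound of Proposition~\ref{prop:approx} almost surely holds for all large $n$. So almost surely, for all large $r$ and \emph{every} Gibbs state $\mu$,
\begin{equation}\label{eq:unif}
\mu(\eta\text{ is not $r$-straight})\le\sum_{s\ge r}Cs^6e^{-s^{1-\alpha}} .
\end{equation}
The same proof applies to Gibbs states in a half-plane $H$, with $G_H$ in place of $G$. A \emph{ray} is a one-sided infinite subpath of $\eta$.

\begin{lem}\label{lem:dir}
Let $r$ be large and let $\eta$ be $r$-straight.
\begin{enumerate}
\item[(a)] For a ray starting at $x$ with $|x|\le r^{1-\alpha/2}$, there is a vector $p$ such that $|\nabla g(y)-p|\le C(\log|y|)^{-c}$ at all its points with $|y|\ge r$.
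\item[(b)] The two ends of an infinite contour have opposite vectors $p$ and $-p$. For some wall, they eventually lie on opposite sides of it.
\end{enumerate}
\end{lem}
\begin{proof}
Let $y,z$ be on the ray, with $r\le|y|\le|z|\le|y|^{1+\alpha/4}+1$. If $y$ comes first, then by convexity and \eqref{eq:straight},
\[
\nabla g(z)\cdot y\ge g(z)-g(z-y)\ge g(y)-C|y|^{1-\alpha/2}.
\]
If $z$ comes first, we get $\nabla g(y)\cdot z\ge g(z)-C|y|^{1-\alpha/2}$ in the same way. In both cases \eqref{eq:cap} gives $|\nabla g(y)-\nabla g(z)|\le C(\log|y|)^{-c}$. Along successive scales $|y|,|y|^{1+\alpha/4},\dots$ these bounds form a geometric series. This proves (a).

For (b), take $y,z$ on the two ends with $|y|,|z|\in[s,s+1]$. Applying \eqref{eq:straight} with a fixed middle point gives $g(y)+g(z)\le g(y-z)+o(s)$. By \eqref{eq:cap}, $\nabla g(y-z)$ is within $o(1)$ of both $\nabla g(y)$ and $-\nabla g(z)$. So the limits are opposite, and $p\cdot y/g(y)\to1$, $p\cdot z/g(z)\to-1$. Any wall whose direction is close enough to $p^\perp$ will do.
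\end{proof}

\section{Ordering half-plane states}\label{sec:order}

We use the usual disagreement criterion. Let $\sigma,\sigma'$ be independent samples from Gibbs states $\nu,\nu'$ in the same region with the same boundary spins. Then
\begin{equation}\label{eq:disagree}
\{\sigma>\sigma'\}\text{ almost surely has no infinite cluster}\quad\Longrightarrow\quad\nu\le\nu' .
\end{equation}
Indeed, reveal both configurations outside a large box, and keep revealing neighbors of revealed sites where $\sigma>\sigma'$. The unrevealed region has ordered boundary conditions, and it contains any fixed finite set with high probability.

\subsection{Wetting}

Fix a wall $L$ and a side $H$. Parts (a) and (b) below are disordered versions of complete wetting \cite{FP} and of the line touching lemma \cite{GH}.

\begin{prop}\label{prop:wet}
The following hold for almost every $(J_e)$.
\begin{enumerate}
\item[(a)] With plus spins on $L$, there is a unique Gibbs state $\nu^+$ in $H$. It has no infinite minus cluster.
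\item[(b)] Consider any Gibbs state in $H$, with any spins on $L$. Almost surely, for each finite $\Delta$, every infinite plus or minus cluster of $H\setminus\Delta$ is adjacent to infinitely many sites of $L$ of its own sign.
\item[(c)] In any such state, $\DD_H$ almost surely does not contain two disjoint rays.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Order $\Z^2$ lexicographically, first by the coordinate normal to $v_L$ and pointing into $H$, then by the coordinate along $v_L$. Let $\Pi_x$ be the set of sites preceding $x$. Let $\overline\nu_x$ and $\underline\nu_x$ be the largest and smallest Gibbs states off $\Pi_x$ with plus spins on $\Pi_x$. As finite sets $B$ increase to $\Pi_x$, the measures $\mu^+(\cdot\mid\sigma_B\equiv+)$ increase to a Gibbs state off $\Pi_x$. It has no infinite minus cluster, by Corollary~\ref{cor:plus}, so it equals $\overline\nu_x$ by \eqref{eq:disagree}.

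By the chain rule,
\[
\sum_{x\in\Lambda_n}\log\frac{\mu^+(\sigma_x=+\mid\sigma_{\Pi_x\cap\Lambda_n}\equiv+)}{\mu^-(\sigma_x=+\mid\sigma_{\Pi_x\cap\Lambda_n}\equiv+)}
=\log\frac{\mu^+(\sigma_{\Lambda_n}\equiv+)}{\mu^-(\sigma_{\Lambda_n}\equiv+)}\le Cn .
\]
Each term is nonnegative, and each denominator is at most $\underline\nu_x(\sigma_x=+)$. Take expectations, divide by $n^2$ and let $n\to\infty$. This gives $\E\log[\overline\nu_0(\sigma_0=+)/\underline\nu_0(\sigma_0=+)]\le0$, so the two states almost surely agree at the origin.

The conditional mean of a spin is strictly increasing in each positively coupled neighbor. So in a monotone coupling, the two states agree on the whole component of the origin in the graph of positive couplings off $\Pi_0$. Suppose another component had more than one Gibbs state with positive probability. Resampling finitely many couplings would join it to the origin while preserving non-uniqueness, a contradiction. Hence $\underline\nu_0=\overline\nu_0$.

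Finally, choose $x$ with $\Pi_x\cap H=\emptyset$. The smallest state in $H$ with plus spins on $L$ dominates $\underline\nu_x$, so it has no infinite minus cluster. Uniqueness follows from \eqref{eq:disagree}.

(b) Suppose this fails for minus clusters. After setting finitely many spins to plus, some site $x$ has positive probability of lying in an infinite minus cluster of $H$ adjacent to no minus site of $L$. Reveal the spins outside $\Lambda_n$, the neighbors of the minus sites of $L$, and the minus clusters of these neighbors in $H\cap\Lambda_n$ together with their boundaries. The unrevealed region has plus boundary spins, except on $H\setminus\Lambda_n$. So the probability above is at most that of a minus path from $x$ to $H\setminus\Lambda_n$, with plus spins on $L$ and minus spins on $H\setminus\Lambda_n$. By (a) this tends to zero.

(c) Outside a large finite set $\Delta$, two disjoint rays enclose a region that they separate from $L$. The sites bordering one ray on the side of this region contain an infinite path of constant sign. Its cluster in $H\setminus\Delta$ violates (b).
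\end{proof}

\subsection{The ordering}

Let $\xi^j$ be the configuration on $L$ that is plus at $\ell_i$ for $i\le j$ and minus for $i>j$. It increases with $j$. Let $a_j$ be the midpoint of $\{\ell_j,\ell_{j+1}\}$. A \emph{half-plane state} is a Gibbs state $\nu$ in $H$ with boundary spins $\xi^0$. Define
\[
W_j=\exp\Big(\beta\sum_{\ell\in L,\,y\in H}J_{\ell y}(\xi^j_\ell-\xi^0_\ell)\sigma_y\Big),\qquad F_\nu(j)=\nu(W_j),\qquad\nu^j=\frac{W_j\,\nu}{F_\nu(j)} .
\]
The function $W_j$ is local. So $\nu\mapsto\nu^j$ is a bijection onto the Gibbs states with boundary spins $\xi^j$, and it preserves extremality. The increments of $\log F_\nu$ are bounded by $C$.

\begin{prop}\label{prop:order}
For almost every $(J_e)$, any two distinct extremal half-plane states can be labeled $\nu,\nu'$ so that $F_{\nu'}(j)/F_\nu(j)$ is nondecreasing in $j\in\Z$ and tends to infinity as $j\to\infty$.
\end{prop}
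\begin{proof}
Take independent samples $\sigma,\sigma'$. Suppose there are infinite paths $Q\subset\{\sigma>\sigma'\}$ and $Q'\subset\{\sigma<\sigma'\}$. Outside a large finite set $\Delta$, one of them separates the other from the plus half of $L$. Say $Q$ separates $Q'$ from it. In $\sigma'$, the path $Q$ is minus and $Q'$ is plus. So the plus cluster in $H\setminus\Delta$ containing the tail of $Q'$ violates Proposition~\ref{prop:wet}(b). The other case is the same, using $\sigma$. Since $\nu\otimes\nu'$ is tail trivial, we can label the states so that $\{\sigma>\sigma'\}$ almost surely has no infinite cluster.

For a finite $\Delta\subset H$ and $\zeta\in\{\pm1\}^\Delta$, let
\[
\rho(j,\zeta)=\nu'(W_j1_{\sigma_\Delta=\zeta})\big/\nu(W_j1_{\sigma_\Delta=\zeta}).
\]
We claim that $\rho$ is nondecreasing in both variables. Raising one spin of $\xi^j$ or of $\zeta$ multiplies the denominator by the mean of an increasing function under $\nu^j(\cdot\mid\sigma_\Delta=\zeta)$. It multiplies the numerator by the mean of the same function under $\nu'^j(\cdot\mid\sigma_\Delta=\zeta)$. The product of these two measures is absolutely continuous with respect to $\nu\otimes\nu'$, so they are ordered by \eqref{eq:disagree}. This proves the claim, and the case $\Delta=\emptyset$ gives monotonicity of $F_{\nu'}/F_\nu$.

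Put $\rho_\Delta=\rho(0,\sigma_\Delta)$, an increasing local function. For $j\ge0$,
\[
F_{\nu'}(j)/F_\nu(j)=\nu^j\big(\rho(j,\sigma_\Delta)\big)\ge\nu^j(\rho_\Delta).
\]
By Proposition~\ref{prop:wet}(a), $\nu^j\to\nu^+$ as $j\to\infty$, and $\nu^+\ge\nu'$. So the limit of the left side is at least $\nu'(\rho_\Delta)=\nu(\rho_\Delta^2)$. Distinct extremal states are mutually singular, so $\nu(\rho_\Delta^2)\to\infty$ as $\Delta\uparrow H$.
\end{proof}

\subsection{Asymptotic slopes}

\begin{prop}\label{prop:slope}
For almost every $(J_e)$, each extremal half-plane state $\nu$ has a vector $p_\nu$ such that
\[
\log F_\nu(j)=p_\nu\cdot a_j+o(|j|)\qquad\text{as }|j|\to\infty,
\]
uniformly in $\nu$.
\end{prop}
\begin{proof}
Under $\nu^j$ there is a ray $\gamma$ starting at $a_j$. By Proposition~\ref{prop:wet}(c) it is the only infinite component of $\eta\cap\DD_H$. So its vector $p$ from Lemma~\ref{lem:dir} is unchanged by altering finitely many spins in $H$ or on $L$. By extremality, $p$ almost surely equals a constant $p_\nu$ that does not depend on $j$.

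Let $D\subset\DD_H$ be a large union of stars, and condition on $\eta\setminus D$. The law in $D$ is $P_D^A$ with $a_j\in A$. By Lemma~\ref{lem:lines}(c) and \eqref{eq:gks}, for any $k$ the conditional probability that $\gamma$ reaches a point $y$ within $D$ is at most
\[
G_D(a_j,y)\frac{\la A\triangle\{a_j,y\}\ra_D}{\la A\ra_D}\le\frac{G_D(a_j,y)}{G_D(a_k,y)}\cdot\frac{\la A\triangle\{a_j\}\triangle\{a_k\}\ra_D}{\la A\ra_D}.
\]
Adding, modulo two, the path from $a_j$ to $a_k$ that runs along the wall multiplies $w^\eta$ by $W_k/W_j$, up to a bounded factor from its two end edges. So the last ratio has $\nu^j$-mean at most $CF_\nu(k)/F_\nu(j)$. Letting $D\uparrow\DD_H$, we obtain
\begin{equation}\label{eq:visit}
\nu^j(y\in\gamma)\le C\,\frac{G_H(a_j,y)}{G_H(a_k,y)}\,\frac{F_\nu(k)}{F_\nu(j)} .
\end{equation}

Let $|a_j|,|a_k|\le n$, and define $r$ by $r^{1-\alpha/2}=n$, so that $r^{1-\alpha}=o(n)$. By \eqref{eq:unif} and Lemma~\ref{lem:dir}(a), there is a point $y$ with $r\le|y|\le r+1$, $\nabla g(y)=p_\nu+o(1)$ and $\nu^j(y\in\gamma)\ge c/r$. By \eqref{eq:visit}, Proposition~\ref{prop:approx} and continuity of $\nabla g$,
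\[
\log\frac{F_\nu(k)}{F_\nu(j)}\ge g(y-a_j)-g(y-a_k)-o(n)=p_\nu\cdot(a_k-a_j)-o(n).
\]
All errors are uniform in $\nu$. Exchanging $j$ and $k$ gives the opposite bound.
\end{proof}

\section{Absence of localized pairs}\label{sec:pairs}

Let $H^1,H^2$ be the two sides of a wall. Half-plane states $\nu_1$ in $H^1$ and $\nu_2$ in $H^2$ form a \emph{localized pair} if
\[
F_{\nu_1}(j)F_{\nu_2}(j)\to0\qquad\text{as }|j|\to\infty .
\]

\begin{prop}\label{prop:pairs}
For almost every $(J_e)$, there is no localized pair.
\end{prop}
\begin{proof}
\emph{Reduction to extremal states.} Write $\nu=\int\pi\,m(d\pi)$ with $\pi$ extremal, so that $F_\nu=\int F_\pi\,m(d\pi)$. The map
\[
\psi(\pi)=\sum_j2^{-|j|}\log\big(F_\pi(j+1)/F_\pi(j)\big)
\]
embeds the order of Proposition~\ref{prop:order} in $\R$. For $m$-almost every $\pi$, both $\{\psi\ge\psi(\pi)\}$ and $\{\psi\le\psi(\pi)\}$ have positive mass. States in the first set have $F\ge F_\pi$ on $j\ge0$, and states in the second have $F\ge F_\pi$ on $j\le0$. Hence $F_\pi\le C_\pi F_\nu$. So if there is a localized pair, there is one made of extremal states.

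For extremal $\nu$, let $f_\nu(k)=\log[F_\nu(m_L(k+1))/F_\nu(m_Lk)]$. Let $\cF^i$ be the set of these sequences for the side $H^i$. By Propositions~\ref{prop:order} and~\ref{prop:slope}:
\begin{enumerate}
\item[(i)] $\cF^i$ is bounded by $C$ and totally ordered pointwise. Distinct $f,\tilde f\in\cF^i$ satisfy $\sum_k|f(k)-\tilde f(k)|=\infty$.
\item[(ii)] The averages of $f$ over $[0,n)$ and over $[-n,0)$ converge to a common slope $\theta(f)$, uniformly over $f\in\cF^i$.
\end{enumerate}
Translating the couplings by $v_L$ shifts the sequences in $\cF^i$ by one step. The sets $\cF^1$ and $\cF^2$ depend on disjoint families of couplings.

Extremality is a Borel condition on the pair $((J_e),\nu)$. So the events below are universally measurable, and measurable selections exist by the Jankov--von Neumann theorem \cite[Theorem~18.1]{Kec}.

\emph{Exceptional slopes.} Let $\Theta^i$ be the set of slopes shared by two distinct elements of $\cF^i$. Different slopes in $\Theta^i$ give disjoint open intervals under $\psi$, so $\Theta^i$ is countable.

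We claim that $\P(t\in\Theta^i)=0$ for each fixed $t$. By ergodicity we may assume that $\{f\in\cF^i:\theta(f)=t\}$ is almost surely nonempty. Its pointwise supremum and infimum are stationary sequences. By the total order and the uniformity in (ii), both have slope $t$. The ergodic theorem shows that they have the same mean, so they are equal. This proves the claim. By independence,
\begin{equation}\label{eq:disjoint}
\Theta^1\cap(-\Theta^2)=\emptyset\qquad\text{almost surely.}
\end{equation}

\emph{The monotone curve.} Let $(f^1,f^2)$ and $(\tilde f^1,\tilde f^2)$ come from two localized pairs. By (ii), each pair has slopes summing to zero. If $\theta(f^1)<\theta(\tilde f^1)$, then $f^1\le\tilde f^1$ and $f^2\ge\tilde f^2$, and symmetrically for the reverse inequality. If the slopes are equal, then $f^1=\tilde f^1$ or $f^2=\tilde f^2$, by \eqref{eq:disjoint}.

In every case, $u=f^1-f^2$ and $\tilde u=\tilde f^1-\tilde f^2$ are pointwise comparable, and
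\begin{equation}\label{eq:curve}
|u-\tilde u|=|f^1-\tilde f^1|+|f^2-\tilde f^2| .
\end{equation}

\emph{Counting.} For a localized pair let $S(k)=\log[F_{\nu_1}(m_Lk)F_{\nu_2}(m_Lk)]$. It has increments $f^1+f^2$ and tends to $-\infty$ in both directions. Call $k\in\Z$ a \emph{peak} if it is the leftmost maximizer of $S$ for some extremal localized pair. The set of peaks is stationary, so it suffices to show that $\varrho=\P(0\text{ is a peak})$ vanishes.

Select a pair for each peak $k$, measurably and covariantly, and denote its functions by $S_k$ and $u_k$. Distinct peaks $k,l$ have distinct pairs $(f^1,f^2)$. So $\sum_j|u_k(j)-u_l(j)|=\infty$, by (i) and \eqref{eq:curve}.

Fix $K>0$. For a peak $k$, only finitely many $l$ satisfy $S_k(l)\ge S_k(k)-K$. Let $R_k<\infty$ be the least nonnegative integer such that
\[
\sum_{|j-k|\le R_k}|u_k(j)-u_l(j)|>K
\]
for all peaks $l\ne k$ among them. For peaks $k\in[0,n)$, put
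\[
U_k=\sum_{0\le j<n}u_k(j)\in[-Cn,Cn].
\]
Suppose that $[k-R_k,k+R_k]\subset[0,n)$, and that another peak $l\in[0,n)$ has $|U_k-U_l|\le K$. Since $u_k$ and $u_l$ are comparable, $\sum_{0\le j<n}|u_k(j)-u_l(j)|\le K$. By \eqref{eq:curve},
\[
S_k(l)-S_k(k)\ge S_l(l)-S_l(k)-K\ge-K .
\]
This contradicts the definition of $R_k$.

So the peaks with $[k-R_k,k+R_k]\subset[0,n)$ have $K$-separated values $U_k$, and there are at most $2Cn/K+1$ of them. By stationarity their expected number is $(\varrho-o(1))n$. Thus $\varrho\le2C/K$ for every $K$.
\end{proof}

\section{Proofs of main theorems}

Theorem~\ref{thm:tension} was proved in Section~\ref{sec:smooth}, and Theorem~\ref{thm:intro} has been reduced to Theorem~\ref{thm:gibbs}.

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
Fix couplings for which the preceding almost sure statements hold for all of the countably many walls. Suppose that an extremal Gibbs state $\mu$ has an infinite contour with positive probability. We will construct a localized pair.

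\emph{Step 1: a single contour crosses a wall.} By \eqref{eq:unif} and Lemma~\ref{lem:dir}(b), there is a wall $L$ such that, with positive probability, some contour $\gamma$ has its two ends eventually on opposite sides of $L$.

We claim that there is then no other infinite contour $\gamma'$. Given the spins outside a side $H^i$, the law in $H^i$ is a Gibbs state. So by Proposition~\ref{prop:wet}(c), neither end of $\gamma'$ can stay on one side, and both ends cross $L$ infinitely often. The two tails of $L$ lie on different sides of $\gamma$, so both ends of $\gamma'$ cross the same tail. They therefore have the same limit of $\nabla g$, contradicting Lemma~\ref{lem:dir}(b).

The event that there is exactly one infinite contour, with its ends eventually on opposite sides of $L$, is a tail event. So it has $\mu$-probability one.

\emph{Step 2: reduction to one path.} Choose integers $r_1<r_2<\cdots$ such that
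\[
\mu(\gamma\text{ visits some }a_j\text{ with }|j|>r_i)\le8^{-i}.
\]
Fix a large $N$, and condition on $\eta$ outside a much larger union of stars $D_0$. From each boundary point of $\eta\cap D_0$, follow the contour until it ends or first reaches a point of $\Lambda_N$. Let $D$ be the graph of edges whose state has not been determined. The conditional law of $\eta\cap D$ is $P^A_D$, where $A$ is the set of points at which the exploration stopped in $\Lambda_N$.

As $D_0\uparrow\DD$, the probability that a finite loop meets both $\Lambda_N$ and $\DD\setminus D_0$ tends to zero. For large $N$ and then large $D_0$, with probability at least $3/4$ we have $A=\{x,y\}$, with $x$ on the side $H^1$ and $y$ on the side $H^2$. By Markov's inequality and $\sum_{i\ge1}2^i8^{-i}=1/3$, there is such a realization $(D,x,y)$ with
\[
P_D^{\{x,y\}}(\text{the path from $x$ to $y$ visits some }a_j\text{ with }|j|>r_i)\le2^{-i}\qquad\text{for all }i\le N .
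\]
Let $D_i$ be $D$ with the points $a_j$, $|j|>r_i$, deleted. By Lemma~\ref{lem:lines}(a),
\begin{equation}\label{eq:slit}
G_{D_i}(x,y)\ge(1-2^{-i})G_D(x,y).
\end{equation}

\emph{Step 3: cutting along the wall.} Deleting all the $a_j$ splits $D$ into graphs $D^1,D^2$ on the two sides. Let $b_j^1,b_j^2$ be the neighbors of $a_j$ on those sides, and put
\[
Q(j)=G_{D^1}(x,b_j^1)\,G_{D^2}(b_j^2,y).
\]

To bound $Q(0)$ below, expand $Z_{D_1}(\{x,y\})$ according to the set $B\subset[-r_1,r_1]$ of indices $j$ for which $a_j$ is used. This set has odd size. With $b^1_B=\{b^1_j:j\in B\}$, inequality \eqref{eq:gks} gives
\[
\la\{x\}\cup b_B^1\ra_{D^1}\le\frac{G_{D^1}(x,b_0^1)}{\la\{b_0^1\}\triangle b_B^1\ra_{D^1}}\le C(r_1)\,G_{D^1}(x,b_0^1),
\]
and similarly on the other side. Since $Z_{D_1}\ge Z_{D^1}Z_{D^2}$, it follows from \eqref{eq:slit} that
\begin{equation}\label{eq:lower}
G_D(x,y)\le C(r_1)\,Q(0).
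\end{equation}

For the upper bound, fix $i$ and $|j|>r_i$, and take $N$ large. Restoring $a_j$ to $D_i$ amounts to adding an edge $\{b_j^1,b_j^2\}$ of weight $t\in[e^{-2\beta},1]$. By \eqref{eq:add} and \eqref{eq:gks},
\[
G_D(x,y)\ge\frac{G_{D_i}(x,y)+tQ(j)}{1+tG_{D_i}(b_j^1,b_j^2)} .
\]
A connection from $b_j^1$ to $b_j^2$ in $D_i$ must pass through some $a_k$ with $|k|\le r_i$. By the random-cluster representation, $G_{D_i}(b_j^1,b_j^2)\le C\sum_{|k|\le r_i}G(a_j,a_k)$. With \eqref{eq:slit} and \eqref{eq:lower}, this gives
\begin{equation}\label{eq:final}
\frac{Q(j)}{Q(0)}\le C(r_1)\Big(2^{-i}+\sum_{|k|\le r_i}G(a_j,a_k)\Big).
\end{equation}

\emph{Step 4: the limit.} The measure $P_{D^1}^{\{x,b_0^1\}}$, together with $\xi^0$, determines spins on $H^1\cap\Lambda_{N/2}$ whose law satisfies the Gibbs equations in the interior of that set. Adding modulo two the path from $b_0^1$ to $b_j^1$ along the wall multiplies $w^\eta$ by $W_j$. So $G_{D^1}(x,b_j^1)/G_{D^1}(x,b_0^1)$ is the mean of $W_j$. The same holds on the other side.

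Along a subsequence $N\to\infty$, these spin laws converge to half-plane states $\nu_1,\nu_2$, and $Q(j)/Q(0)\to F_{\nu_1}(j)F_{\nu_2}(j)$. By Proposition~\ref{prop:decay} we may assume that $G(a_j,a_k)\to0$ as $|j|\to\infty$, for each $k$. Letting $N\to\infty$, then $|j|\to\infty$ and then $i\to\infty$ in \eqref{eq:final} shows that $(\nu_1,\nu_2)$ is a localized pair. This contradicts Proposition~\ref{prop:pairs}. Item 1 follows for extremal states, and then for all states by extremal decomposition.

For item 2, let $\mu$ be extremal. A site in an infinite cluster is surrounded by no loop. Since all contours are loops, all infinite clusters have the same sign. By tail triviality, one of the two signs almost surely has no infinite cluster. If that sign is minus, \eqref{eq:disagree} gives $\mu^+\le\mu$, so $\mu=\mu^+$. If it is plus, then $\mu=\mu^-$.
\end{proof}

\end{document}
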